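\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Load}{\texttt{load}}
\newcommand{\Store}{\texttt{store}}
\newcommand{\CAS}{\texttt{CAS}}
\newcommand{\op}[1]{\textup{\textsf{\textbf{#1}}}}
\newcommand{\cell}[1]{\textup{\textsf{#1}}}
\newcommand{\open}{\mathrm{open}}
\newcommand{\closed}{\mathrm{closed}}
\SetKwFor{Times}{repeat}{:}{}
\DontPrintSemicolon

\title{Logarithmic Latency Despite Contention,\\ Without Timing Assumptions}
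\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $P$ processes sharing a memory in which simultaneous updates to a cell are served one at a time. Bender et al.\ (2026) built registers with latency $O(\log P)$ in this setting, assuming that all processes run at roughly the same speed. We show that no assumption on speeds is needed. Our scheduler is adaptive, sees the entire past, and may suspend any process for any length of time. It only cannot predict the coins of the step it is about to schedule.

We implement $M$ registers, each supporting load, store and CAS, in $O(M+P^3\log P)$ words. Every operation finishes within $O(\log P)$ of its own steps in the worst case. In executions of any length, all but an expected $1/\mathrm{poly}(P)$ fraction of the operations also spend only $O(\log P)$ time waiting in hardware queues. Hence a wait-free algorithm with step complexity $T\le\mathrm{poly}(P)$ can be run with latency $O(T\log P)$, contention included. This gives fetch-and-add objects, queues and ordered sets of integers with polylogarithmic latency under arbitrary delays.

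We also show that the latency is optimal up to a factor of $O(\log\log P)$ for any amount of space, that a single register with polylogarithmic latency needs $P/\mathrm{polylog}\,P$ words, and that the latency becomes polynomial if the scheduler sees coins in advance or if loads queue behind other loads.
\end{abstract}

\section{Introduction}

Concurrent algorithms are usually analyzed by counting steps, as if any number of processes could modify a memory cell in unit time. Hardware instead serializes these modifications. This effect, \defn{memory contention}, can make an algorithm with few steps slow.

Dwork, Herlihy and Waarts~\cite{DHW97} proposed charging an operation for its \emph{stalls} as well as its steps. Under this measure, the worst-case picture is negative. Ellen, Hendler and Shavit~\cite{EHS12} proved that in every nonblocking counter, stack or queue for $P$ processes, some operation incurs $\Omega(P)$ stalls. Positive results have therefore restricted the timing of the processes. Most recently, Bender, Blelloch, Farach-Colton, Hu, Johnson, Oshman and Zhou~\cite{BBF26} obtained read/write and compare-and-swap (CAS) registers with latency $O(\log P)$ with high probability, under a stochastic scheduler that runs every process at a constant rate. They propose non-adversarial schedulers as the route to scalability. Among their open directions are tolerating context switches, allowing writes to delay reads, and obtaining scalable fetch-and-add objects and dictionaries.

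This paper shows that the timing of the processes can be left entirely to the adversary. Randomization lets us simulate the whole contention-free asynchronous shared memory, on hardware with contention, with slowdown $O(\log P)$.

\subsection{Overview of Our Scheduler Model}

\paragraph{Modeling contention.}
We use the Concurrent-Read Queue-Write (CRQW) machine of~\cite{BBF26}. Updates to a cell wait in a queue, which serves one update per timestep. We also let the adversary make a load wait for the updates ahead of it.

\paragraph{The scheduler.}
In each timestep, an adversary chooses which operations are invoked and which processes take a step. It knows the entire past, including all local states and earlier coin flips, and it has no fairness obligation. Since it can suspend a process forever, we measure the \emph{latency} of an operation as its number of steps plus its number of stalls. This equals the elapsed time if the process is scheduled whenever it is ready.

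The one restriction is that a process can flip a coin and act on it in the same step: ``with probability $p$, invoke this CAS''. This is the probabilistic-write model of randomized consensus~\cite{CIL94,Asp12}. It covers oblivious schedulers, and adaptive schedulers that learn private coins only through their effect on shared memory.

\paragraph{Comparison to the stochastic model.}
Bender et al.\ also hide some randomness from the scheduler, but their analysis allows it to learn a process's decision to write one step before the write. Thus neither model contains the other. Theorem~\ref{thm:lower}(c) shows that such advance knowledge cannot be tolerated once timing is arbitrary.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
Fix a constant $c\ge1$. For all $M$ and $\ell$, there is a linearizable implementation of $M$ registers of $\ell$ bits, each supporting load, store and CAS, with the following properties.
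\begin{enumerate}[label=\textup{(\roman*)}]
\item In every execution, every operation takes $O(\log P)$ steps. In particular, the implementation is wait-free.
\item There is a constant $K$ such that, for every $N$ and every adversary that invokes at most $N$ operations, the expected number of operations with latency above $K\log P$ is $O(N/P^c)$.
\item It uses $O(M+P^3\log P)$ words of $\max\{\ell,\log M\}+O(\log P)$ bits.
\end{enumerate}
\end{theorem}

If $N$ is polynomial in $P$, then (ii) with a suitable $c$ says that, with high probability, \emph{all} operations have latency $O(\log P)$. The memory, the word size and the latency threshold do not depend on $N$. No instruction incurs more than $P$ stalls, so the expected total latency is $O(N\log P)$ for every $N$.

Theorem~\ref{thm:main} applies as a black box to existing wait-free algorithms (Section~\ref{sec:apps}). From known step bounds~\cite{Obr14,NR23,FR24}, it gives fetch-and-add with latency $O(\log^3P)$, queues with polylogarithmic latency, and ordered sets over $\{1,\dots,U\}$ with latency $O(\log U\log P)$. To our knowledge, these are the first implementations of these objects whose steps and stalls are both polylogarithmic under arbitrary delays. They do not contradict~\cite{EHS12}: slow executions exist, but the adversary cannot make them likely.

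We give up two features of~\cite{BBF26}. First, in very long executions we bound the fraction of slow operations, whereas they bound the probability of a slow operation at each fixed time. We count operations because our adversary can wait for an unlucky configuration and then freeze it until any later time. Second, they use $O(1)$ words per register with no additive term. The next theorem shows that a polynomial additive term is unavoidable, as are both of our remaining assumptions.

\begin{theorem}\label{thm:lower}
Consider a linearizable implementation of a one-bit read/write register in which an operation running alone terminates with probability $1$. Suppose that for every adversary that invokes at most $P$ operations, with probability greater than $3/4$, no operation has latency above $L$. Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $L=\Omega(\log P/\log\log P)$, regardless of space.
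\item If the implementation uses $m$ shared cells, then $mL^2=\Omega(P)$.
\item If the adversary sees the coins of a step before scheduling it, then $L=\Omega(P^{1/2})$.
\item If loads are queued in the same way as updates, then $L=\Omega(P^{1/3})$.
\end{enumerate}
Parts \textup{(a)--(c)} hold even if loads never stall.
\end{theorem}

By (b), every constant-space register, including those of~\cite{BBF26}, has latency $\Omega(\sqrt P)$ with constant probability against our scheduler. Part (c) is essentially the argument of~\cite{DHW97,HS03}, and is included for completeness.

\section{The Adversarial CRQW Model}\label{sec:model}

The processes have identifiers $1,\dots,P$. By rounding up, we assume that $P\ge2$ is a power of two. Logarithms are base $2$, $c$ is an integer, and hidden constants may depend on $c$. Shared cells support the instructions \Load, \Store{} and \CAS. We call \Store{} and \CAS{} instructions \defn{updates}, whether or not they change the cell.

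\paragraph{Executions.}
A process is \defn{ready} if it is not waiting for an instruction to be applied. Timestep $t$ proceeds as follows.
\begin{enumerate}
\item Knowing everything that happened before $t$, the adversary assigns new operations to idle processes and schedules any set of ready processes. The adversary may be randomized.
\item Each scheduled process takes a \defn{step}. It draws finitely many fresh random bits, performs $O(1)$ local computation, and invokes at most one shared instruction.
\item New updates join the FIFO queues of their cells, with ties ordered by the adversary.
\item The adversary applies any set of pending loads. A load must be applied once all updates invoked on its cell in or before its own timestep have been applied.
\item The head of every nonempty queue is applied.
\end{enumerate}
Applying every load immediately gives the machine of~\cite{BBF26}. Listing the instructions in order of application gives an ordinary interleaved execution. We argue correctness in that ordering, and a \emph{moment} means a point in it.

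\paragraph{Operation latency.}
An instruction invoked in timestep $t$ and applied in timestep $t'$ incurs $t'-t$ \defn{stalls}. The \defn{latency} of an operation, complete or not, is its number of steps plus its number of stalls. In each timestep in which an instruction stalls, another update is applied to the same cell, and we say that this update \emph{causes} the stall. We use two simple consequences.
\begin{itemize}
\item An update causes at most one stall to each process, so it affects at most $P$ operations.
\item If a cell never has two pending updates, each instruction on it incurs at most one stall. This holds for cells with a single writer.
\end{itemize}

We call an implementation \defn{fast} if it satisfies (i) and (ii) of Theorem~\ref{thm:main}. The adversary knows the whole past, so any surrounding program that works on other cells can be treated as part of it. A fast implementation therefore stays fast when used as a subroutine.

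\section{Technical Overview}

\paragraph{Changing a cell once.}
Suppose that many processes want to change a cell once. Each repeatedly loads it and, if it is unchanged, invokes a CAS with a probability that starts at $1/P$ and then doubles. This loop appears in Aspnes's conciliator~\cite{Asp12}, and similar back-on loops appear in~\cite{BB17,BBF26}. A process's next probability is essentially the sum of its earlier ones. So, under any schedule, many CASes can be invoked only after an unlikely run of failed coin flips.

This breaks down when the cell is reused. The adversary runs one process until its probability is constant, suspends it, and repeats with the next. After collecting $\Omega(P)$ such \emph{stale} processes, it releases them together.

\paragraph{A log and a rarely written root.}
We write each version of a register to a fresh cell of a log, and find the last version by binary search. A stale process then threatens only an obsolete cell. To bound space, the log is split into blocks. Hazard pointers~\cite{Mic04} prevent the reuse of a block that a stale process can still access.

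A root cell must point to the current blocks, so it changes forever. We arrange that it is almost never urgent to change it. The root names the next block in advance, and there are $\Theta(P\log P)$ opportunities to advance it before that block is full. Each opportunity is taken with probability only $1/(8P)$. Even if all processes are suspended at such a step and released together, the expected number of updates is at most $1/8$.

\paragraph{Sharing the logs.}
A log for every register would multiply the space by $\mathrm{poly}(P)$. Instead, an idle register occupies two cells, and it borrows a log when it is updated. Attaching a log is urgent, so stale processes could accumulate again. We prevent this by never detaching a log while an operation older than its attachment is running on the register. The stale processes at a register then all come from a single attachment.

\section{Basic Tools}

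\subsection{Versioned Registers}

Both layers of the construction implement the following interface, which is a weak form of read-modify-write.

\begin{definition}
A \defn{versioned register} goes through versions $0,1,2,\dots$, each of which has a value. The latest version is \emph{current}. Its operation is $\op{try}(f)$, where the \defn{rule} $f$ is a procedure that takes a value and returns a value or $\bot$. A rule may access memory outside the implementation. A try returns either \emph{success} or a value, subject to the following conditions.
\begin{enumerate}[label=(V\arabic*)]
\item Each value passed to $f$, and the value returned by an unsuccessful try, belongs to a version that was current at some moment between the invocation of the try and that call or return.
\item Versions are created only by tries. A try creates at most one, and returns success exactly when it does. The new version is created after the try's last call to $f$ and holds the result of that call. The argument of that call is the value of the immediately preceding version, which was created before the call began.
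\item If a try is unsuccessful, then one of its calls to $f$ returned $\bot$, or some version was created during the try.
\end{enumerate}
The operation $\op{read}$ is a try whose rule always returns $\bot$. By (V1), it is an atomic read. Steps and stalls inside a rule are accounted for separately from those of the try.
\end{definition}

The next lemma is the usual double-attempt argument~\cite{ADT95}.

\begin{lemma}\label{lem:two}
Suppose a process performs two tries on a register after moment $t$, and none of their rule calls returns $\bot$. Then, before the second try returns, a version is created by some try whose last rule call began after $t$.
\end{lemma}
\begin{proof}
By (V2) and (V3), a version is created during each of the two tries. The predecessor of the later one was thus created after $t$. Apply (V2) to the later one.
\end{proof}

\subsection{Races}

\begin{algorithm}[H]
\caption{$\op{race}(C,\mathit{old},\mathit{new})$, where $\mathit{new}\ne\mathit{old}$}
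\For{$\pi=1/P,\ 2/P,\ 4/P,\ \dots,\ 1$}{
  \lIf{$\Load(C)\ne\mathit{old}$}{\Return false}
  \textbf{with probability} $\pi$: \Return $\CAS(C,\mathit{old},\mathit{new})$\;
}
\end{algorithm}

A call takes $O(\log P)$ steps. We call its probabilistic steps \defn{tickets}. A ticket has \emph{mass} $\pi$, and is \emph{won} if the CAS is invoked.

A \defn{race} is a set of such calls, with the same $C$ and $\mathit{old}$, that satisfies three conditions:
\begin{itemize}
\item no process makes two of the calls;
\item $C$ holds $\mathit{old}$ when the first call begins;
\item no other update is pending on $C$ between the beginning of the first call and the end of the last.
\end{itemize}
The \defn{weight} of a race is the number of CASes it invokes. We order all tickets by timestep and then by process identifier, and reveal their coins in this order.

\begin{lemma}\label{lem:race}
Suppose that at most $k$ races are marked during an execution, and that the decision to mark a race is made before the coin of its first ticket is revealed. Then their total weight is at least $\lambda$ with probability at most $5^k(2/3)^\lambda$.
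\end{lemma}
\begin{proof}
Call a ticket \emph{late} if an earlier ticket of its race was won, and \emph{early} otherwise. Consider a race of weight $W\ge1$, and let $\Lambda$ be the total mass of its lost early tickets. We claim that its late tickets have total mass at most $1+\Lambda$.

Let $t_0$ be the timestep of the first won ticket. The queue was empty, so $C$ changes in timestep $t_0$, and every load invoked later in the race sees the change. A late ticket is played in timestep $t_0$ or later, so it is the last ticket of its call. For the same reason, the previous tickets of that call were played before $t_0$, so they are early and lost. The mass of a ticket is $1/P$ plus the masses of the previous tickets of its call. Summing over at most $P$ calls proves the claim.

Assign a factor to each ticket of mass $\pi$ in a marked race:
\[
\begin{array}{c|cc}
 & \text{lost} & \text{won}\\ \hline
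\text{early} & e^{\pi/2} & 1/2\\
\text{late} & e^{-\pi/2} & \tfrac32e^{-\pi/2}
\end{array}
\]
Given the past, each factor has expectation at most $1$, because
\[
(1-\pi)e^{\pi/2}+\frac\pi2\le\frac{1-\pi}{1-\pi/2}+\frac\pi2\le1
\qquad\text{and}\qquad
\Bigl(1+\frac\pi2\Bigr)e^{-\pi/2}\le1 .
\]
There are at most $kP(1+\log P)$ factors, so their product has expectation at most $1$. A race of weight $W\ge1$ contributes at least
\[
e^{\Lambda/2}\cdot\tfrac12\cdot(3/2)^{W-1}\cdot e^{-(1+\Lambda)/2}\ \ge\ (3/2)^W/5,
\]
and a race of weight $0$ contributes at least $1$. Hence $\E[(3/2)^{\text{total weight}}]\le5^k$, and Markov's inequality finishes the proof.
\end{proof}

\section{Logged Registers}\label{sec:log}

Our first construction uses $\Theta(P\log P)$ words per register. We call its registers \defn{logged registers}.

\begin{theorem}\label{thm:log}
There is a fast implementation of $J\le P^{O(1)}$ versioned registers with $\ell$-bit values that uses $O((J+P^2)P\log P)$ words of $\ell+O(\log P)$ bits. Each try calls its rule at most once.
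\end{theorem}

\subsection{Algorithm Overview}

Let $n=16(c+2)P\log P$. A \defn{block} is an array of $n$ cells, each holding a bit and a value. A \defn{handle} is the address of a block together with a bit. With respect to a handle, a cell is \emph{filled} if its bit equals the handle's bit, and \emph{empty} otherwise.

Each register has a cell \cell{Root} that holds a triple $(A,B,u)$ of two handles and a value. Initially both blocks are empty and $u$ is the initial value. The \defn{window} of the triple consists of the cells of $A$ followed by those of $B$, numbered $1,\dots,2n$. Each process $p$ has a single-writer cell $\cell{Haz}[p]$ and a private pool of $9P$ blocks. Each block in a pool is \emph{free} or \emph{retired}, and initially all are free and empty.

The procedure $\op{search}(r)$ is a binary search of the window of $r=(A,B,u)$. It treats an imaginary cell $0$ as filled with value $u$, and an imaginary cell $2n+1$ as empty. It returns $(j,v,y)$ such that it saw cell $j$ filled with value $v$, and saw cell $j+1$ empty with content $y$. The set $\Pi_j$ of cells that it loads is determined by $j$ and has size $O(\log P)$.

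\begin{algorithm}[H]
\caption{$\op{try}(f)$ on a logged register, by process $p$}\label{alg:log}
$r\gets\Load(\cell{Root})$\;
\Times{three times}{
  $\Store(\cell{Haz}[p],r)$;\quad $r'\gets\Load(\cell{Root})$\;
  \If(\tcp*[f]{$r=(A,B,u)$ is validated}){$r'=r$}{
    $(j,v,y)\gets\op{search}(r)$\;
    \lIf{$j\ge n$}{$r^+\gets(B,\ \text{handle of a free block},\ \text{value loaded from cell }n)$}
    \If{$j<2n$}{
      $v'\gets f(v)$;\quad \textbf{if} $v'=\bot$ \textbf{then} \Return $v$\;
      \textbf{if} $j\ge n$ \textbf{then with probability} $\frac1{8P}$: $\CAS(\cell{Root},r,r^+)$ \tcp*{lottery}
      \lIf{$\op{race}(\text{cell }j+1,\ y,\ (\text{bit of its handle},v'))$}{\Return success}
      \Return $v$\;
    }
    \textbf{if} $\Load(\cell{Root})=r$ \textbf{then} $\CAS(\cell{Root},r,r^+)$ \tcp*{forced shift}
    $r'\gets\Load(\cell{Root})$\;
  }
  $r\gets r'$\;
}
\Return the value field of $r$ \tcp*{timeout}
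\end{algorithm}

A CAS on \cell{Root} is a \defn{shift}. It is \emph{voluntary} if it comes from the lottery, and \emph{forced} otherwise. When a shift succeeds, the new block leaves the process's pool, and $A$ enters the pool as a retired block.

\paragraph{Recycling blocks.}
Each process works in \emph{rounds}. In a round it loads all $P$ cells of \cell{Haz}. It then frees every block that was retired when the round began and is named in none of the loaded triples. It flips the bit in the handle of each freed block.

A round consists of $O(P)$ tasks, each taking $O(\log P)$ steps with a local search tree. The process performs a constant number of tasks at the end of every operation, enough that a round lasts at most $P$ operations. An operation retires at most three blocks. So at most $2P+3P$ blocks are retired at the end of a round, and at most $8P$ at any time. A free block is therefore always available.

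\subsection{Correctness and Wait-Freedom}

Every operation takes $O(\log P)$ steps by inspection. A \defn{segment} is one use of a block, lasting from when it enters a root until it is freed. Fix a register. Its \defn{epoch} is the number of successful shifts so far. Let $X_0,X_1$ be its initial segments, and let $X_{e+1}$ be the segment installed by the $e$-th successful shift. The $i$-th cell of $X_e$ has \emph{position} $en+i$. Filling position $k$ creates version $k$, whose value is the value written there.

\begin{lemma}\label{lem:protect}
Suppose $p$ validates $r$ in epoch $e$. Until $p$ next stores to $\cell{Haz}[p]$, neither $X_e$ nor $X_{e+1}$ is freed, and \cell{Root} holds $r$ if and only if the epoch is still $e$.
\end{lemma}
\begin{proof}
Every block is in exactly one root or one pool. A round that could free $X_e$ or $X_{e+1}$ begins after that segment leaves the root, hence after the validation. It therefore finds $r$ in $\cell{Haz}[p]$, unless $p$ has overwritten it. The root can return to $r$ after epoch $e$ only if the block of $X_e$ is freed and installed again.
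\end{proof}

All block accesses and shifts occur under this protection. So they reach the intended segment, and a shift from $r$ can succeed only in epoch $e$.

\begin{lemma}\label{lem:inv}
In epoch $e$, the positions filled so far are $1,\dots,k$ for some $k$ with $en\le k\le(e+2)n$, and the root holds $X_e$, $X_{e+1}$ and the value of version $en$.
\end{lemma}
\begin{proof}
We use induction over the execution. A block enters a root empty: if it was used before, it was full when retired, no CAS on it succeeded afterwards, and its handle's bit has been flipped. A CAS on a block cell expects an empty content, so each position is filled at most once. A process attempts to fill position $en+j+1$ only if it saw position $en+j$ filled, or if $j=0$, in which case $k\ge en$ by induction. No position above $(e+2)n$ is accessible in epoch $e$. Finally, a shift from epoch $e$ requires $j\ge n$. Thus $k\ge(e+1)n$, and $r^+$ contains the value of version $(e+1)n$.
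\end{proof}

\begin{lemma}\label{lem:logspec}
Algorithm~\ref{alg:log} satisfies \textup{(V1)--(V3)}. The calls to \op{race} on a given cell of a given segment form a race.
\end{lemma}
\begin{proof}
Suppose a try validates in epoch $e$ and finds $j<2n$. Position $en+j+1$ was empty at the validation, and position $en+j$ was filled (or is $0$) by the end of the search. Versions are created one at a time, so version $en+j$, whose value is $v$, was current at some moment in between. This gives (V1). If the try's CAS on the cell succeeds, it creates version $en+j+1$, which gives (V2). If its call to \op{race} fails, another process has created that version since the search, which gives (V3).

Now consider a timeout. Each iteration replaces $r$ by a triple loaded in a strictly later epoch. This is clear when validation fails, and follows from the forced shift when $j=2n$. If the first load occurred in epoch $e_0$, the last thus occurred in an epoch $e\ge e_0+3$. The current version was at most $(e_0+2)n<en$ at the first load, and at least $en$ at the last. So version $en$ was created during the try. This gives (V1) and (V3).

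Finally, a process that returns from \op{race} leaves the cell filled, so it never joins the same race again. By Lemma~\ref{lem:protect}, all calls in one segment end before the block is freed. So no other update is pending on the cell during these calls.
\end{proof}

\subsection{Latency Analysis}

Fix an adversary that invokes at most $N$ operations, and let $\lambda$ be a sufficiently large constant multiple of $\log P$. The cells of \cell{Haz} contribute $O(1)$ stalls per operation. It remains to consider blocks and roots.

\begin{lemma}\label{lem:blocks}
The expected number of operations with more than $6\lambda$ stalls at block cells is $O(N/P^c)$.
\end{lemma}
\begin{proof}
An iteration accesses only the window cells in $\Pi_j\cup\{n\}$ for some $j$. Split each of these sets into its parts in the two blocks. This gives a fixed family $\mathcal F$ of at most $4n+2$ subsets of $\{1,\dots,n\}$, each of size at most $k=O(\log P)$. Call a segment \emph{crowded} if, for some $S\in\mathcal F$, the races on its cells in $S$ have total weight above $\lambda$. An operation that does not stall in a crowded segment incurs at most $2\lambda$ stalls at block cells per iteration.

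Number the segments in the order of their first tickets. At most $N$ segments have a ticket. Fix $m$ and $S\in\mathcal F$, and mark the races on the cells $S$ of the $m$-th segment. By Lemma~\ref{lem:race} and a union bound over $S$, this segment is crowded with probability at most $(4n+2)5^k(2/3)^\lambda$. A segment receives at most $nP$ updates, so at most $nP^2$ operations stall in it. The expectation in the lemma is therefore at most
\[
N\cdot nP^2\cdot(4n+2)\,5^k(2/3)^\lambda=O(N/P^c).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:forced}
The number $F$ of forced shifts satisfies $\E[F]\le N/P^{c+1}$.
\end{lemma}
\begin{proof}
Say that epoch $e$ of a register \emph{overflows} if $X_{e+1}$ becomes full before the epoch ends. A forced shift from epoch $e$ requires an overflow, since the process sees $j=2n$ and then sees that the epoch is still $e$. Each process makes at most one forced shift from a given epoch.

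A process that fills a cell of $X_{e+1}$ during epoch $e$ has validated in epoch $e$ and found $j\ge n$. So each such cell is preceded by its own lottery for epoch $e$, and an overflow requires $n$ lotteries. Order these lotteries as we ordered tickets, and suppose one of the first $n/2$ is won, in timestep $t$. If epoch $e$ has not yet ended, fewer than $n/2$ cells of $X_{e+1}$ are filled at the start of timestep $t$. The shift is applied within $P$ timesteps, and then epoch $e$ is over. At most one version is created per timestep, because the creator of a version must first observe its predecessor. Since $n/2+P<n$, the epoch does not overflow.

Thus an overflow requires the first $n/2$ lotteries to be lost. This has probability at most $(1-\frac1{8P})^{n/2}\le P^{-c-2}$. Over all registers, at most $N$ epochs have a lottery, and each overflow accounts for at most $P$ forced shifts.
\end{proof}

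\begin{lemma}\label{lem:roots}
All but an expected $O(N/P^c)$ operations incur $O(\lambda)$ stalls at roots.
\end{lemma}
\begin{proof}
A \emph{busy interval} of a root is a maximal run of timesteps in each of which an update is applied to it. The interval is \emph{long} if its length exceeds $\lambda$. The stalls of an instruction lie in a single busy interval, and an operation executes $O(1)$ instructions on the root. So it suffices to count the operations that stall in long intervals. Their number is at most $P$ times the total length of these intervals.

Exactly $T$ shifts are invoked during a busy interval of length $T$. The intervals in which at least half of the shifts are forced have total length at most $2F$. Every other interval contains more than $T/2$ won lotteries.

A busy interval starts in a timestep in which some process is scheduled to play a lottery or make a forced shift on that root. There are at most $3N$ such (root, timestep) pairs, and each is determined before the coins of its timestep are drawn. Given such a pair, let $Y$ be the number of lotteries won on that root in the $T$ timesteps starting there. At most $PT$ lotteries are played, so $\E[4^Y]\le(1+\frac3{8P})^{PT}\le e^{3T/8}$. Hence
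\[
\Pr[Y\ge T/2]\le(e^{3/8}/2)^T\le(3/4)^T .
\]
By Lemma~\ref{lem:forced}, the expected number of operations that stall in long intervals is at most
\[
P\Bigl(2\,\E[F]+3N\sum_{T>\lambda}T(3/4)^T\Bigr)=O(N/P^c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Correctness is Lemma~\ref{lem:logspec}, and the latency bound follows from Lemmas~\ref{lem:blocks} and~\ref{lem:roots}. There are $2J+9P^2$ blocks of $n$ cells each, and each process uses $O(P)$ words of local memory.
\end{proof}

\section{Registers with Constant Space Overhead}\label{sec:many}

We now share $O(P^2)$ logged registers among any number of versioned registers.

\begin{theorem}\label{thm:many}
There is a fast implementation of $M$ versioned registers with $\ell$-bit values that uses $O(M+P^3\log P)$ words of $\max\{\ell,\log M\}+O(\log P)$ bits. Each try calls its rule at most twice.
\end{theorem}

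\subsection{Algorithm Overview}

Each process $p$ has a single-writer cell $\cell{Ann}[p]$ and owns $7P$ \defn{proxies}. A proxy $R$ is a logged register with values of the form $(v,\open)$ or $(v,\closed)$. It comes with a flag $\cell{Stop}[R]$ that only its owner writes. The owner records locally whether $R$ is \emph{free}, \emph{attached} to a register, or \emph{retired} from a register. Initially all proxies are free.

Each register $x$ has two cells. The cell $\cell{H}[x]$ holds a counter modulo $3$ and the name of a proxy, and is initially $(0,\mathrm{nil})$. The cell $\cell{V}[x]$ holds a counter modulo $3$ and a value, and is initially $(0,\text{initial value of }x)$.

For a proxy $R$ and a rule $f$, define the rule $\hat f(v,s)$ as follows.
\begin{itemize}
\item If $s=\closed$, return $\bot$.
\item Otherwise, load $\cell{Stop}[R]$. If it is $1$, return $(v,\closed)$.
\item Otherwise, call $f(v)$. Return $\bot$ if the result is $\bot$, and $(\text{result},\open)$ if not.
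\end{itemize}

\begin{algorithm}[H]
\caption{$\op{try}(f)$ on register $x$, by process $p$}\label{alg:many}
$\Store(\cell{Ann}[p],x)$\;
$(g,R)\gets\Load(\cell{H}[x])$\;
$(g',v)\gets\Load(\cell{V}[x])$\;
\If{$g'\ne g$}{
  \lIf{$R.\op{try}(\hat f)$ \textup{succeeds and writes an open value}}{\Return success}\label{ln:proxy}
  $(v,s)\gets R.\op{read}()$\;
  \lIf{$s=\open$}{\Return $v$}\label{ln:open}
}
$v'\gets f(v)$;\quad \textbf{if} $v'=\bot$ \textbf{then} \Return $v$\;\label{ln:closed}
take a free proxy $R'$;\quad $\Store(\cell{Stop}[R'],0)$;\quad set $R'$ to $(v',\open)$ with one try\;\label{ln:prep}
\If{$\op{race}(\cell{H}[x],\ (g,R),\ (g+1\bmod3,\ R'))$}{
  mark $R'$ as attached to $x$, with counter $g+1\bmod 3$;\quad \Return success\;
}
\Return $v$ \tcp*{$R'$ remains free}
\end{algorithm}

The owner $p$ of a proxy $R$ that is attached to $x$ with counter $g$ detaches it by a \defn{write-back}:
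\begin{enumerate}
\item It stores $x$ in $\cell{Ann}[p]$, and then $1$ in $\cell{Stop}[R]$.
\item It performs $R.\op{try}(\hat f)$ twice, where $f$ always returns $\bot$.
\item It reads $(v,s)$ from $R$, stores $(g,v)$ in $\cell{V}[x]$, and marks $R$ as retired from $x$.
\end{enumerate}

\paragraph{Recycling proxies.}
Each process again works in rounds. In a round it loads all $P$ cells of \cell{Ann}. It then considers each of its proxies that was attached to, or retired from, some register $x$ when the round began. If no loaded entry equals $x$, it writes the proxy back if it was attached, and frees it if it was retired. A round consists of $O(P)$ tasks. The process performs a constant number of them after each run of Algorithm~\ref{alg:many}, before the operation returns, so that a round lasts at most $P$ operations.

Temporary attachment is in the spirit of lock inflation~\cite{BKMS98}, and the scans implement grace periods~\cite{MS98}.

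\subsection{Correctness and Wait-Freedom}

Fix a register $x$. A \defn{visit} to $x$ is a run of Algorithm~\ref{alg:many} on $x$ or a write-back for $x$. It begins when its store to \cell{Ann} is applied. The $i$-th successful CAS on $\cell{H}[x]$ starts \defn{generation} $i$, and we write $R_i$ for the proxy it installs. Generation $i$ \emph{closes} when $R_i$ next takes a value $(v,\closed)$, and this $v$ is its \emph{final value}. Generation $0$ counts as closed and written back from the outset, with the initial value as its final value.

\begin{lemma}\label{lem:grace}
Let $i\ge1$. A visit to $x$ that begins before generation $i$ starts ends before the write-back of generation $i$ begins. A visit to $x$ that begins before $R_i$ is retired from generation $i$ ends before $R_i$ is next freed.
\end{lemma}
\begin{proof}
In each case, the round responsible begins after the visit does and finds no entry equal to $x$. The visitor's entry equals $x$ throughout the visit.
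\end{proof}

\begin{lemma}\label{lem:gen}
The following statements hold in every execution.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Generation $i\ge1$ closes during its write-back, before the read in step 3. After that, $R_i$ does not change until it is freed.
\item Generation $i+1$ starts only after generation $i$ closes.
\item Suppose a try loads $\cell{H}[x]$ in generation $i$. Then generation $i+1$ does not close before the visit ends. If $g'=g$, then generation $i$ is closed and $v$ is its final value. If $g'\ne g$, then $i\ge1$ and $R_i$ is not freed before the visit ends.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove the three statements together by induction over the execution.

(a) By (c), only the owner accesses a free proxy. So line~\ref{ln:prep} succeeds by (V3), and $R_i$ is installed open with $\cell{Stop}[R_i]=0$. From then until it is freed, $R_i$ is changed only by rules of the form $\hat f$. These cannot close it before the write-back sets the flag, and they never change a closed value. If one of the write-back's rule calls returns $\bot$, then $R_i$ was already closed. Otherwise, by Lemma~\ref{lem:two}, a version is created by a rule call that began after the flag was set. That version is closed.

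(b) Consider a try that loaded $\cell{H}[x]$ in generation $i$. By (b) and (c), the generation is $i$ or $i+1$ throughout the rest of its visit. These have different counters, so its CAS can succeed only in generation $i$. It reaches line~\ref{ln:closed} only if $g'=g$ or it has read a closed value from $R_i$. In both cases generation $i$ is closed.

(c) The visit began before generation $i+1$ started. By Lemma~\ref{lem:grace} and (a), it ends before the write-back of generation $i+1$ begins, and so before that generation closes.

By (a) and (b), the write-back of any generation $j$ begins before generation $j+1$ starts. By Lemma~\ref{lem:grace}, it therefore ends before the write-back of generation $j+1$ begins. Thus write-backs for $x$ occur in order and do not overlap. In particular, the write-back of generation $i-2$, if there is one, ended before generation $i$ started.

It follows that the try loads from $\cell{V}[x]$ the counter and final value of a generation $j\in\{i-2,i-1,i\}$, where $j\ge0$. So $g'=g$ exactly when $j=i$. If $j<i$, then $R_i$ had not been retired when the visit began, and Lemma~\ref{lem:grace} applies.
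\end{proof}

\begin{lemma}\label{lem:pool}
Every process always has a free proxy.
\end{lemma}
\begin{proof}
Fix an owner. By Lemma~\ref{lem:gen}(a,b), it has at most one proxy attached to each register. At the end of a round it also has at most one proxy retired from each register, since a round that retires a proxy from $x$ frees the previous one.

A round sees at most $P$ announced registers, and at most $P$ proxies are attached during it. So at its end at most $2P$ proxies are attached. At most $3P$ are retired, of which at most $2P$ are new and at most $P$ are old. The next round puts at most $P$ more into use, and $6P<7P$.
\end{proof}

\begin{lemma}\label{lem:manyspec}
Algorithm~\ref{alg:many} satisfies \textup{(V1)--(V3)}.
\end{lemma}
\begin{proof}
We define the versions of $x$ as follows. A version is created when a generation starts, with the value $v'$ of the successful try. A version is also created whenever the proxy of the current generation receives a new open version. By Lemma~\ref{lem:gen}, the value of $x$ is that of $R_i$ while generation $i$ is open. It then equals the final value of generation $i$ until generation $i+1$ starts.

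Consider a try that loads $\cell{H}[x]$ in generation $i$. The open versions of $R_i$ that it encounters are versions of $x$. So (V1) and (V2) for lines~\ref{ln:proxy}--\ref{ln:open} follow from the same properties of $R_i$. If the try returns at line~\ref{ln:open}, then $R_i$ was open throughout line~\ref{ln:proxy}, and the inner try was unsuccessful. Hence either $f$ returned $\bot$, or an open version of $R_i$ was created during the inner try. This is (V3).

If the try reaches line~\ref{ln:closed}, then $v$ is the final value of generation $i$. It is current immediately after the later of two events: the load of $\cell{H}[x]$ and the closing of generation $i$. This gives (V1). If the try's CAS succeeds, it creates the very next version, which gives (V2). If its call to \op{race} fails, then generation $i+1$ started during the try, which gives (V3).
\end{proof}

\subsection{Latency Analysis}

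\begin{proof}[Proof of Theorem~\ref{thm:many}]
Correctness is Lemma~\ref{lem:manyspec}. The space bound follows from Theorem~\ref{thm:log} with $J=7P^2$. An operation, including its recycling tasks, makes $O(1)$ operations on proxies and $O(\log P)$ other steps. By Theorem~\ref{thm:log}, all but an expected $O(N/P^c)$ of the $O(N)$ proxy operations have latency $O(\log P)$.

The cells of \cell{Ann} and \cell{Stop} have single writers. A cell $\cell{V}[x]$ never has two pending updates, since write-backs for $x$ do not overlap. These cells contribute $O(1)$ stalls per operation.

It remains to consider $\cell{H}[x]$. The calls to \op{race} that try to start generation $i+1$ begin after generation $i$ closes. By Lemma~\ref{lem:gen}(c), they end before generation $i+1$ closes. Hence calls for different generations never overlap. A process makes at most one call per generation, so the calls for each generation form a race. If a visit begins in generation $i$, then it ends before generation $i+1$ closes, by Lemmas~\ref{lem:grace} and~\ref{lem:gen}(a). It can therefore overlap only the races that start generations $i$ and $i+1$.

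Over all registers, at most $N$ of these races have a ticket. Number them in the order of their first tickets. By Lemma~\ref{lem:race}, each has weight above $\lambda$ with probability at most $5(2/3)^\lambda$. Each causes stalls to at most $P^2$ operations. So for a suitable $\lambda=O(\log P)$, all but an expected $5NP^2(2/3)^\lambda=O(N/P^c)$ operations incur at most $2\lambda$ stalls at $\cell{H}[x]$.
\end{proof}

\subsection{Putting the Pieces Together}

It remains to support stores and CAS on the same register. We adapt the two-object construction of Jayanti, Jayanti and Jayanti~\cite{JJJ23} to our interface.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take two separate copies of the implementation of Theorem~\ref{thm:many}. Represent each simulated register by a versioned register $W$ in the first copy and a versioned register $Z$ in the second. Each holds a value and a bit, and the bits are initially equal. The simulated value is the value field of $Z$. We use three rules.
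\begin{itemize}
\item $\mathit{put}_a(w)$, on $W$: read $z$ from $Z$. If $z.\mathrm{value}=a$ or $z.\mathrm{bit}\ne w.\mathrm{bit}$, return $\bot$. Otherwise return $(a,1-w.\mathrm{bit})$.
\item $\mathit{help}(z)$, on $Z$: read $w$ from $W$. Return $w$ if $w.\mathrm{bit}\ne z.\mathrm{bit}$, and $\bot$ otherwise.
\item $\mathit{swap}_{a,b}(z)$, on $Z$: call $\mathit{help}(z)$, and return its result if it is not $\bot$. Otherwise return $(b,z.\mathrm{bit})$ if $z.\mathrm{value}=a$, and $\bot$ if not.
\end{itemize}
A rule accesses only the other copy, so a process never runs two operations in the same copy at once.

A load reads $Z$. A store of $a$ performs $W.\op{try}(\mathit{put}_a)$ and then two calls of $Z.\op{try}(\mathit{help})$. A CAS from $a$ to $a$ is a load followed by a comparison. A CAS from $a$ to $b\ne a$ performs $Z.\op{try}(\mathit{swap}_{a,b})$ up to twice. It returns true as soon as it creates a version through the branch $(b,z.\mathrm{bit})$, and returns false if this never happens.

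Call a new version of $W$ a \emph{deposit}, and call a version of $Z$ produced by $\mathit{help}$ a \emph{transfer}. A deposit is \emph{pending} while the two bits differ.

\emph{Claim 1. Deposits and transfers alternate, and each transfer copies the pending deposit.} Consider the first violation. If it is a deposit, its rule read $Z$ at a moment when nothing was pending, and by (V2) $W$ has not changed since. A transfer in between would be an earlier violation, so still nothing is pending. If it is a transfer, its rule read $W$ at a moment when that deposit was pending, and $Z$ has not changed since. A deposit in between would be an earlier violation, so the same deposit is still pending. Neither case is a violation.

\emph{Claim 2. The simulated value is not constant over an interval in which two versions of $Z$ are created.} This is clear unless both versions are transfers. In that case, let the later one write $a$. The rule that produced its deposit read $Z$ after the previous transfer, as in the proof of Claim 1, and saw a value other than $a$.

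We now linearize. A load is linearized by (V1), and a successful CAS with $b\ne a$ at the version it creates. For a failed CAS, either a rule call returned $\bot$, or by (V2) and (V3) a version was created during each of its two tries. By (V1) or Claim 2, respectively, the simulated value differed from $a$ at some moment of the operation. We linearize it there.

Consider a store of $a$. If it makes no deposit and one of its rule calls reads the value $a$ from $Z$, we linearize it at that read. Otherwise, some deposit is pending at a moment $t$ during its try on $W$. Indeed, by (V1)--(V3), either a deposit is made during this try, or $W$ is unchanged and a rule call sees different bits. If the store makes a deposit itself, we take $t$ just after that deposit.

Suppose no transfer occurs between $t$ and the end of the store's two tries on $Z$. Then none of their rule calls returns $\bot$. By Lemma~\ref{lem:two}, a version of $Z$ is created by a rule call that began after $t$. That call sees the pending deposit, so the version is a transfer, a contradiction. We linearize the store at the first transfer after $t$ if the deposit is its own, and immediately before that transfer otherwise. Among incomplete operations, we linearize the stores whose deposits were transferred and the CASes that created their own version. Every operation now agrees with the simulated value.

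Each simulated operation makes at most nine operations on versioned registers, counting those inside rules. Properties (i)--(iii) follow from Theorem~\ref{thm:many}.
\end{proof}

\section{Lower Bounds}

We prove Theorem~\ref{thm:lower}. The register is initially $0$, and $L\ge1$ is an integer. The adversary \emph{wins} if some operation has latency above $L$. By hypothesis, every adversary that invokes at most $P$ operations wins with probability less than $1/4$. In particular, the adversary wins if more than $L$ instructions join one queue in the same timestep.

Fix an execution in which process $P$ performs a read alone from the initial configuration, in at most $L$ steps. Let $S$ be the set of cells it accesses, so $|S|\le L$. If the other processes invoke only writes of $1$, then
\begin{equation}\label{eq:S}
\text{no write can return before an update is invoked on a cell of $S$.}
\end{equation}
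Otherwise process $P$ could repeat this execution after the write, and return $0$.

\begin{proof}[Proof of (a)]
We combine a growth argument like that of~\cite{BBF26} with the mutually invisible processes of~\cite{YA94,AGN21}. The \emph{solo run} of a process $i<P$ is its random execution of a write of $1$, alone, from the initial configuration. Define
\[
w_t(C)=\sum_{i<P}\Pr[\text{the solo run of $i$ invokes an update on $C$ in its first $t$ steps}],
\]
and let $w_t=\max\{1,\sup_Cw_t(C)\}$. Then $w_0=1$. A solo run ends within $L$ steps with probability above $3/4$, so \eqref{eq:S} gives $Lw_L\ge\frac34(P-1)$. We show that $w_{t+1}\le257L^2w_t$ for $t<L$. It follows that $L(257L^2)^L\ge\frac34(P-1)$, which proves (a).

Fix a cell $C$. Let $a$ be the sum, over $i<P$, of the probability that step $t+1$ of the solo run of $i$ is an update on $C$. Put $\rho=1/(16Lw_t)$ and $\mu=\rho a$, and suppose that $\mu>16L$.

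The adversary selects each process $i<P$ independently with probability $\rho$. It runs writes of $1$ on the selected processes one after another, for up to $t$ steps each. It abandons a process as soon as that process accesses a cell on which another has invoked an update. It then schedules all remaining unfinished processes in a single timestep. Couple this execution with independent solo runs by using the same coins. The instructions that each process invokes are then a prefix of those of its solo run.

A \emph{candidate} is a selected process whose solo run updates $C$ in step $t+1$. It is \emph{spoiled} if a cell that it accesses in its first $t$ solo steps is updated in the first $t$ solo steps of another selected process. The number of candidates is a sum of independent indicators with mean $\mu$. By Chebyshev's inequality, it is at least $\mu/2$ with probability at least $1-4/\mu\ge3/4$. Given its own run, a candidate is spoiled with probability at most $L\rho w_t=1/16$. By Markov's inequality, fewer than $\mu/4$ candidates are spoiled with probability at least $3/4$.

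So with probability at least $1/2$, more than $\mu/4>L$ candidates are unspoiled. They all update $C$ in the final timestep, and the adversary wins. This contradiction shows that $a\le256L^2w_t$, and hence $w_{t+1}(C)\le257L^2w_t$.
\end{proof}

For (b) and (d), the adversary fixes a set of \emph{target} instructions, all of which must go through queues. To \emph{park} an operation, it runs the operation alone until the probability that its next step invokes a target is at least $1/(4L)$. The operation \emph{escapes} if it invokes a target before this point.

\begin{lemma}\label{lem:park}
Suppose the adversary tries to park one operation on each of the processes $1,\dots,P-1$ in turn. Suppose that none of these operations can return without invoking a target, and that the targets involve at most $m$ cells. Then $mL^2\ge(P-1)/64$.
\end{lemma}
\begin{proof}
Suppose not. The adversary stops as soon as it wins. Each operation escapes within $L$ steps with probability at most $1/4$, and an operation that takes more steps gives a win. By Markov's inequality, with probability at least $1/2$ the adversary either wins or parks at least $(P-1)/2$ operations.

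In the latter case it schedules all parked operations together. The number of targets invoked is a sum of independent indicators with mean $\mu\ge(P-1)/(8L)>8mL$. By Chebyshev's inequality, it is at least $\mu/2>mL$ with probability at least $1/2$. Then some queue receives more than $L$ instructions. The adversary wins with probability at least $1/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of (b)]
The targets are all updates. Each operation writes the complement of the last completed write's value, or $1$ if there is none. An operation that escapes is run alone to completion. Parked operations have invoked only loads, so to the other processes the execution looks sequential. If a write returned without an update, a subsequent read by process $P$ would return the old value. So Lemma~\ref{lem:park} applies.
\end{proof}

\begin{proof}[Proof of (c)]
The adversary runs writes of $1$ on processes $1,\dots,P-1$ in turn. It stops each one just before its first update on $S$, which it can foresee. By \eqref{eq:S}, no write returns, so either all of them are stopped or the adversary wins. It then schedules them together, and some queue receives at least $(P-1)/L$ updates. Hence $L^2\ge P-1$.
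\end{proof}

\begin{proof}[Proof of (d)]
Process $P$ first writes $1$ alone. Unless the adversary wins, this write accesses a set $S'$ of at most $L$ cells. The targets are all instructions on $S'$, and the remaining operations are reads. When a read escapes, its target instruction is applied and its process is never scheduled again.

Deleting the write from this execution changes only the contents of $S'$ and the responses to the escaping instructions. A read that returned without invoking a target would thus return the same value with and without the write, which violates linearizability. So Lemma~\ref{lem:park} applies with $m=L$.
\end{proof}

\section{Applications}\label{sec:apps}

\begin{corollary}\label{cor:compose}
Let $\mathcal D$ be a deterministic linearizable implementation of an object in the standard asynchronous model. Suppose that it uses $M$ cells with load, store and CAS, and that every operation takes at most $T\le P^{O(1)}$ steps. Then the object has a wait-free linearizable implementation with $O(M+P^3\log P)$ shared words in which, for every constant $c$ fixed in advance and every adversary that invokes at most $N$ operations, all but an expected $O(N/P^c)$ operations have latency $O(T\log P)$.
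\end{corollary}
\begin{proof}
Run $\mathcal D$ on the memory of Theorem~\ref{thm:main}, with a constant $c'$ such that $P^{c'}\ge TP^c$. Linearizability is preserved by composition~\cite{HW90}. There are at most $NT$ simulated instructions, so an expected $O(NT/P^{c'})$ of them have latency above $K\log P$. An operation that contains none of these has latency $O(T\log P)$.
\end{proof}

The table lists three known wait-free implementations from single-word CAS, their worst-case step bounds without contention, and the resulting latency. Here $q$ bounds the length of the queue, and $\log q$ and $\log U$ are at most polynomial in $P$. The ordered set supports insertion, deletion, membership, predecessor, rank and selection.

\begin{center}
\begin{tabular}{l|l|l}
Object & Known step bound & Latency under contention\\ \hline
Fetch-and-add~\cite{Obr14} & $O(\log^2P)$ & $O(\log^3P)$\\
FIFO queue~\cite{NR23} & $O(\log^2P+\log q)$ & $O(\log^3P+\log q\log P)$\\
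Ordered subset of $\{1,\dots,U\}$~\cite{FR24} & $O(\log U)$ & $O(\log U\log P)$
\end{tabular}
\end{center}

These implementations use counters or allocate memory as operations arrive, so $\ell$ and $M$ must be large enough for the intended number of operations. This requirement comes from them and not from the simulation.

\section{Related Work}

\subsection{Restricted Schedulers}

Gibbons, Matias and Ramachandran~\cite{GMR98} analyze queued memory under a greedy schedule, and Bender et al.~\cite{BBF26} under a stochastic one. Ben-David and Blelloch~\cite{BB17} study back-off protocols with adversarial delays, for a single batch of operations. Restricting the scheduler's knowledge of coins, and leaving timing arbitrary, is common in work on consensus~\cite{CIL94,Asp12}. There the usual goal is to reduce the number of steps in a one-shot task. We use the same restriction to reduce stalls in long-lived objects.

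\subsection{Accounting for Contention}

The lower bounds of~\cite{DHW97,HS03,EHS12} gather many processes that are about to update the same cell. Yang and Anderson~\cite{YA94}, and Alistarh, Gelashvili and Nadiradze~\cite{AGN21}, prove step bounds of the form $\Omega(\log P/\log\kappa)$ when write contention is at most $\kappa$ in \emph{every} execution. Theorem~\ref{thm:lower}(a) needs contention to be low only with constant probability. The lower bound of~\cite{BBF26} holds for a greedy scheduler and for expected latency, but it weakens as space grows. Ours uses the stronger scheduler and is independent of space.

\subsection{Analysis of Concurrent Data Structures}

The step bounds in Section~\ref{sec:apps} come from propagating operations up a tree, a technique that goes back to~\cite{ADT95}. Under an adversarial schedule, all processes can meet at the root of such a tree, so these bounds alone say nothing about stalls. Our block recycling is a standard deamortization of hazard pointers~\cite{Mic04,BW20}. Here it limits contention as well as ensuring safe reuse.

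\section{Conclusion and Future Directions}

In a wait-free algorithm, write contention need only cost a logarithmic factor, whatever the speeds of the processes, provided that the scheduler cannot predict coins. Three questions remain.
\begin{itemize}
\item Is the optimal latency of a CAS register $\Theta(\log P)$, $\Theta(\log P/\log\log P)$, or in between?
\item For logarithmic latency, the additive space term lies between $\Omega(P/\log^2P)$ and $O(P^3\log P)$. Can it be made nearly linear?
\item Theorem~\ref{thm:lower}(d) uses an adaptive scheduler. Can contention among loads also be removed against an oblivious one?
\end{itemize}

\end{document}
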